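\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\ee}{\mathfrak e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\allowdisplaybreaks

\begin{document}

\title[Large waves without heat conduction]{Stability of shock waves and
Riemann solutions of arbitrary strength for the compressible Navier-Stokes
equations without heat conduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A viscous gas that does not conduct heat has no mechanism for damping its
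entropy, and the general stability theory of viscous shock waves does not
apply to it. We prove that, for an ideal gas with adiabatic exponent
$1<\gamma<3$, the viscous shock waves are nevertheless asymptotically stable
at every Mach number. The perturbations are small, but they need not be
integrable or have zero mass, and no derivative of the entropy is required.
More generally, the viscous wave pattern of every Riemann solution without
vacuum is stable, whatever the strengths of its waves, if these are initially
far apart. The contact discontinuity may be replaced by any bounded entropy
layer. The proof rests on the parabolic equation for the effective viscous
flux, which yields an exact energy identity for the defects in the
Rankine-Hugoniot relations.
\end{abstract}

\maketitle

\section{Introduction}

The one-dimensional motion of a viscous gas with density $\rho$, velocity $u$
and temperature $\theta$ is governed by the compressible Navier-Stokes
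equations
\begin{align*}
&\rho_t+(\rho u)_y=0,\\
&(\rho u)_t+(\rho u^2+p)_y=\mu u_{yy},\\
&(\rho E)_t+(\rho uE+pu)_y=(\mu uu_y+\kappa\theta_y)_y .
\end{align*}
Here $\mu>0$ is the viscosity and $\kappa\ge0$ the heat conductivity. For an
ideal gas $p=R\rho\theta$ and $E=c_v\theta+u^2/2$, and the adiabatic exponent
is $\gamma=1+R/c_v$. This paper deals with the case $\kappa=0$. In the
Lagrangian mass coordinate $x$, with $v=1/\rho$, the equations become
\begin{align}
v_t&=u_x,\label{v}\\
u_t+p_x&=\mu\Big(\frac{u_x}{v}\Big)_x,\label{u}\\
p_t+\gamma p\,\frac{u_x}{v}&=(\gamma-1)\mu\Big(\frac{u_x}{v}\Big)^2.\label{p}
\end{align}
The normalized entropy and the effective viscous flux are
\[
s=\log(pv^\gamma),\qquad G=\mu\frac{u_x}{v}-p .
\]
Every compressive shock of the Euler equations is smoothed by
\eqref{v}--\eqref{p} into an explicit traveling wave, the viscous shock wave.
This goes back to Taylor \cite{Taylor}; for $\kappa>0$ see Gilbarg
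\cite{Gilbarg}.

The stability of weak viscous shock waves was first proved, for perturbations
of zero mass, by Matsumura--Nishihara \cite{MN85}, Goodman \cite{Go86} and
Kawashima--Matsumura \cite{KM}. General masses were treated by Liu \cite{Liu}
and Szepessy--Xin \cite{SX}. Kang--Vasseur \cite{KV} developed a weighted
relative entropy method with shifts, and Kang--Vasseur--Wang \cite{KVW} used it
to prove the stability of generic weak Riemann solutions for $\kappa>0$.

Less is known at large amplitude. For isentropic gases the restriction on the
strength was removed by Vasseur--Yao \cite{VY} and He--Huang \cite{HH}. For
$\kappa>0$, Mascia--Zumbrun \cite{MZ} reduced nonlinear stability to a spectral
condition. Humpherys--Lyng--Zumbrun \cite{HLZ} checked this condition
numerically over a wide range of parameters, and Humpherys \cite{Hu} recently
proved spectral stability for sufficiently strong shocks.

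The reduction in \cite{MZ} needs the coupling condition of Shizuta--Kawashima
\cite{SK}, which fails when $\kappa=0$. Indeed, any bounded entropy
distribution at constant pressure and velocity is then a steady state.
Liu--Zeng \cite{LZ} studied small perturbations of a constant state in this
case. Global solutions with large data were constructed by Li--Xin \cite{LX}
and Li \cite{Li}. The work closest to ours is that of Guo--Li--Wu--Xu
\cite{GLWX}. They obtained the $H^1$ stability, up to a time-dependent shift,
of a rarefaction wave followed by a viscous shock, in the line of \cite{KVW},
which is a theory of weak shocks. We know of no stability result for
\eqref{v}--\eqref{p} that admits a shock of large amplitude.

It is therefore natural to ask \textit{whether the shock waves of a gas without
heat conduction, and the wave patterns that contain them, are stable at all
amplitudes}. We show that they are when $1<\gamma<3$. This range contains the
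exponents of all ordinary gases.

We write $\|\cdot\|_q$ for the norm of $L^q=L^q(\R)$, and the norm of an
intersection of spaces is the sum of the norms. For a single shock the result
reads as follows.

\begin{theorem}[\textbf{Stability of shock waves}]\label{single}
Let $1<\gamma<3$, and let $(\bar v,\bar u,\bar p)(x-\sigma t)$ be a viscous
shock wave of \eqref{v}--\eqref{p} with positive end pressures and arbitrary
amplitude. There are $\varepsilon_0,C>0$ with the following property. If
\[
\varepsilon:=\|(u_0-\bar u,\,p_0-\bar p,\,G_0-\bar G)\|_{H^1}
+\|s_0-\bar s\|_{L^2\cap L^\infty}\le\varepsilon_0,
\]
then the Cauchy problem has a unique global strong solution. There is
$X\in C^1([0,\infty))$ such that, with the profile evaluated at
$x-\sigma t-X(t)$,
\begin{gather*}
\sup_{t\ge0}\big(\|(u-\bar u,\,p-\bar p,\,G-\bar G)\|_{H^1}
+\|s-\bar s\|_{L^2\cap L^\infty}\big)\le C\varepsilon,\\
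\lim_{t\to\infty}\big(\|(u-\bar u,\,p-\bar p,\,G-\bar G)\|_\infty
+|\dot X|\big)=0 .
\end{gather*}
Moreover, $s-\bar s$ converges in $L^2\cap L^\infty$ as $t\to\infty$.
\end{theorem}

Theorem \ref{single} is a corollary of Theorem \ref{main} below, which covers
all Riemann solutions without vacuum.

The starting point of the proof is the idea of Li--Xin \cite{LX}. They take $G$
as an unknown, estimate it with singular weights through its closed parabolic
equation, and recover the pressure and the entropy from ordinary differential
equations along the particle paths. Their weights are negative powers of the
initial density. Ours are negative powers of $-G$ itself, which is small ahead
of a strong shock. We apply them to the three quantities by which a solution
fails to satisfy the Rankine-Hugoniot relations. The equation for $G$ then
gives an exact identity, Proposition \ref{identity}, whose terms have the right
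signs across a shock of any strength. Away from the shock we pass to the
acoustic energy. The passage is dissipative, because the two energies weight
incoming and outgoing sound waves differently.

Several other ingredients are borrowed. Up to the weights, the quadratic form
in Proposition \ref{identity} is the one used for antiderivatives in \cite{KM}.
Replacing antiderivatives by fluxes, and using monotone weights, are ideas of
Goodman \cite{Go91,Go86}. The acoustic energy comes from one of Harten's
generalized entropies \cite{Ha}. Weights that move with a shifted shock are
used in \cite{KV,KVW}, and the smoothing of rarefaction waves follows
\cite{MN86}.

Section \ref{secmain} contains the reformulation and the main theorem, and
Section \ref{secloc} the local theory. The a priori estimates are derived in
Sections \ref{secout} and \ref{seclayer}, and the theorems are proved in
Section \ref{secglo}.

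\section{Reformulation in terms of the effective viscous flux and main results}
\label{secmain}

By scaling we may take $\mu=R=1$. Set
\[
g=\gamma-1,\qquad \theta=pv,\qquad w=\frac{u_x}{v},\qquad P=-G=p-w .
\]
Then \eqref{v}--\eqref{p} read
\begin{gather}
u_t+P_x=0,\qquad u_x=vw,\label{S1}\\
v_t=vw,\qquad p_t=-(p+gP)w,\label{S2}
\end{gather}
and they imply
\begin{equation}\label{S4}
\theta_t=-gPu_x,\qquad s_t=\frac{gw^2}{p}.
\end{equation}
Differentiating $vP=\theta-u_x$ in time gives the flux equation of \cite{LX}:
\begin{equation}\label{S3}
P_t=\frac{P_{xx}}{v}-\gamma Pw .
\end{equation}
We write $U=(u,p,P,s)$, and we denote by $c=(\gamma p/v)^{1/2}$ the sound
speed.

Fix a solution without vacuum of the Riemann problem for the Euler equations.
It has outer states $U_\pm=(u_\pm,p_\pm,p_\pm,s_\pm)$ and middle states
$U_*^\pm=(u_*,p_*,p_*,s_*^\pm)$, and the latter are separated by a contact
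discontinuity. The wave that joins $U_*^\pm$ to $U_\pm$ is a shock, with speed
$\sigma_\pm\gtrless0$, if $p_\pm<p_*$. Otherwise it is a rarefaction wave,
possibly trivial. We attach to it a smooth wave $U^\pm(x,t)$ depending on a
large parameter $d$.

\medskip
\noindent\textbf{Shocks.} Here $U^\pm=\bar U^\pm(\xi_\pm)$, where $\bar U^\pm$
is the viscous profile, $X_\pm(t)$ is a shift, and
\[
\xi_\pm=x\mp2d-\sigma_\pm t-X_\pm(t).
\]
To describe the profile, we may assume after a reflection that its speed
$\sigma$ is positive. The number $V=v+p/\sigma^2$ is the same on both sides of
the shock. Measure $v,u,p,x,t$ in the units $V$, $\sigma V$, $\sigma^2V$,
$(\sigma V)^{-1}$, $(\sigma^2V)^{-1}$, and add a suitable constant to $u$. The
equations are unchanged, the speed becomes $1$, and the Rankine-Hugoniot
relations say that on both sides
\[
u=p=1-v,\qquad \theta=\tfrac g2u^2+k_0
\]
for a constant $k_0$. We call these the \emph{normalized units} of the shock.
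In these units $p_*$ and $p_+$ are the roots of
$B(y)=y-\frac{\gamma+1}{2}y^2-k_0$, so that
\[
p_*=\frac{1+\alpha}{\gamma+1},\qquad p_+=\frac{1-\alpha}{\gamma+1},\qquad
0<\alpha<1 .
\]
In particular,
\begin{equation}\label{lax}
c>1\ \text{ behind the shock},\qquad c<1\ \text{ ahead of it}.
\end{equation}
The profile is given by
\begin{equation}\label{profile}
\bar u=\bar P=1-\bar v=\frac{1-\alpha\tanh(\alpha\xi/2)}{\gamma+1},\qquad
\bar\theta=\frac g2\bar u^2+k_0 .
\end{equation}
The function $b=-\bar u'=B(\bar u)$ is comparable to $e^{-\alpha|\xi|}$. The
derivatives of $\bar U$, the difference $\bar p-\bar P$, and the distance of
$\bar U$ to its limit on each half line are all $O(b)$.

\medskip
\noindent\textbf{Rarefaction waves.} Here $U^\pm$, with $P^\pm=p^\pm$, is the
simple wave of the Euler equations whose characteristic speed $\lambda=\pm c$
solves
\[
\lambda_t+\lambda\lambda_x=0,\qquad \lambda(x,0)=\Lambda_\pm(x/d).
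\]
The function $\Lambda_\pm$ is fixed, smooth and nondecreasing, and it joins the
two end values of $\lambda$. Its derivative is unimodal and supported in
$\pm[2,3]$. As $t\to\infty$, $U^\pm$ approaches the centered rarefaction wave
uniformly.

\medskip
\noindent\textbf{The wave pattern.} Let $s^\sharp\in L^\infty$ satisfy
$s^\sharp(x)=s_*^\pm$ for $\pm x\ge d$. Fix a smooth $\vartheta:\R\to[0,1]$
with $\vartheta=0$ on $(-\infty,0]$ and $\vartheta=1$ on $[1,\infty)$. Define
$\tilde U=(\tilde u,\tilde p,\tilde P,\tilde s)$ and $\tilde v$ by
\[
\tilde U=(u_*,p_*,p_*,s^\sharp)+\sum_\pm\vartheta(\pm x-d)\,(U^\pm-U_*^\pm),
\qquad \tilde p\,\tilde v^\gamma=e^{\tilde s}.
\]
Thus $\tilde U=U^\pm$ in $\cO_\pm:=\{\pm x>d+1\}$. We write $\tilde U^0$ for
the pattern with zero shifts. Given initial data $(v_0,u_0,p_0)$, we put
$P_0=p_0-u_0'/v_0$ and
\[
\varepsilon=\|(u_0-\tilde u^0,\,p_0-\tilde p^0,\,P_0-\tilde P^0)\|_{H^1}
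+\|s_0-\tilde s^0\|_{L^2\cap L^\infty},
\]
where the pattern is evaluated at $t=0$.

\begin{definition}
A strong solution on $[0,T]$ is a solution of \eqref{S1}--\eqref{S2} that takes
the initial data, for which $v$ and $p$ lie between positive constants and
\begin{gather*}
(u-\tilde u^0,\,p-\tilde p^0,\,P-\tilde P^0)\in C([0,T];H^1),\qquad
(P_t,P_{xx})\in L^2(0,T;L^2),\\
s-\tilde s^0\in C([0,T];L^2\cap L^\infty).
\end{gather*}
It is global if it is a strong solution on $[0,T]$ for every $T$.
\end{definition}

\begin{theorem}[\textbf{Stability of Riemann solutions}]\label{main}
Let $1<\gamma<3$. Fix a Riemann solution without vacuum and a number $S>0$.
There are $\varepsilon_0,d_0,C>0$ such that, whenever
\[
d\ge d_0,\qquad \|s^\sharp\|_\infty\le S,\qquad \varepsilon\le\varepsilon_0,
\]
the Cauchy problem has a unique global strong solution. For each shock there is
a shift $X_i\in C^1([0,\infty))$, and the following hold.

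(i) For all $t\ge0$,
\[
\|(u-\tilde u,\,p-\tilde p,\,P-\tilde P)\|_{H^1}
+\|s-\tilde s\|_{L^2\cap L^\infty}\le C(\varepsilon+d^{-1/8}).
\]

(ii) As $t\to\infty$, $\|(u-\tilde u,\,p-\tilde p,\,P-\tilde P)\|_\infty\to0$
and $\dot X_i\to0$.

(iii) As $t\to\infty$, $s-\tilde s$ converges in $L^2\cap L^\infty$.
\end{theorem}

\begin{remark}
No smallness is imposed on the shocks, on the rarefaction waves or on
$s^\sharp$. The layer $s^\sharp$ may be a single jump, which gives the contact
discontinuity itself, or it may oscillate arbitrarily. The limit in (iii) is
not zero in general, because the entropy is not damped.
\end{remark}

\begin{remark}
The data $(\tilde v^0,\tilde u^0,\tilde p^0)|_{t=0}$ satisfy
$\varepsilon=O(d^{-1/2})$, so the hypotheses are not empty. In Theorem
\ref{single}, any perturbation of $(v,u,p)$ that is small in
$H^1\times H^2\times H^1$ is admissible. Compared with an $H^1$ theory, we ask
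for one more derivative of the flux and one fewer of the entropy.
\end{remark}

\begin{remark}
We do not treat $\gamma\ge3$, large perturbations, or large waves that overlap
initially. The condition $\gamma<3$ is used only for the sign of one term in
\eqref{Q}.
\end{remark}

\section{Local existence}\label{secloc}

\begin{proposition}\label{local}
If $\varepsilon<\infty$ and $\inf p_0>0$, there is a unique strong solution on
some interval $[0,T]$. For a given pattern, $T$ depends only on an upper bound
for $\varepsilon+1/\inf p_0$. The same holds with any later initial time.
\end{proposition}

\begin{proof}
Let $\mathcal X$ be the set of $P$ with $P(0)=P_0$ such that $P-\tilde P^0$
belongs to $C([0,T];H^1)$ and has norm at most $2\varepsilon+1$. Given
$P\in\mathcal X$, solve the ordinary differential equations \eqref{S2} with
$w=p-P$. Since $H^1$ is an algebra, for small $T$ we obtain $p-\tilde p^0$ and
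$\log(v/v_0)$ in $C^1([0,T];H^1)$, with $p$ and $v$ between positive constants.
As elements of $C([0,T];H^1)$ they depend on $P$ with Lipschitz constant $CT$.

Consider the equation $f_t-f_{xx}/v=h$. Multiplying it by $f-f_{xx}$ gives
\[
\sup_{[0,T]}\|f\|_{H^1}^2\le e^{CT}\Big(\|f(0)\|_{H^1}^2
+C\int_0^T\|h\|_2^2\,dt\Big),
\]
and also bounds $(f_t,f_{xx})$ in $L^2(0,T;L^2)$. No derivative of $v$ is used,
and the equation is solvable by the method of continuity. Let $P^*$ solve
$P^*_t-P^*_{xx}/v=-\gamma Pw$ with $P^*(0)=P_0$. Then $P^*\in\mathcal X$ for
small $T$. For two inputs $P_1,P_2$, the difference $P_1^*-P_2^*$ solves the
same linear equation with $v=v_1$ and
\[
h=P^*_{2,xx}\,(v_1^{-1}-v_2^{-1})-\gamma(P_1w_1-P_2w_2).
\]
The norm of $h$ in $L^2(0,T;L^2)$ is at most
$C\sqrt T\sup_t\|P_1-P_2\|_{H^1}$. Hence $P\mapsto P^*$ is a contraction for
small $T$.

For the fixed point, set $u=u_0-\int_0^tP_x\,dt'$. By \eqref{S2} and
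\eqref{S3}, $(vw)_t=-P_{xx}=u_{xt}$, so that $u_x=vw$. The regularity of $u$
and $s$ follows from \eqref{S1} and \eqref{S4}. Conversely, every strong
solution satisfies \eqref{S3} and is therefore the fixed point on a short
interval. This gives uniqueness.
\end{proof}

\section{A priori estimates on the whole line}\label{secout}

Let $U$ be a strong solution on $[0,T]$. In this section and the next, $C$ and
$c_1$ denote positive constants, and $O(\cdot)$ a pointwise bound with such a
constant. They depend only on $\gamma$, the Riemann solution and $S$. In
particular they do not depend on $T$, on $d$, or on the parameters
$L,\delta,\tau$ introduced below. We always assume that $L$ is large, that
$\delta$ and $\varepsilon$ are small, and that $d\ge L^2$. The symbol $\iint$
denotes integration over $\R\times(0,T)$.

We first define the shifts. Fix a nonnegative $\zeta\in C_c^\infty(-1,1)$,
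$\zeta\not\equiv0$. For each shock $i$ we require
\begin{equation}\label{orth}
\int\big(u-\bar u^i(\xi_i)\big)\zeta(\xi_i)\,dx=0 .
\end{equation}
Since $(\bar u^i)'<0$, this holds at $t=0$ for some $X_i(0)=O(\varepsilon)$.
By \eqref{S1}, it is preserved by the equation
\begin{equation}\label{X}
\dot X_i=\frac{\int(P-\sigma_iu)\,\zeta'(\xi_i)\,dx}
{\int u\,\zeta'(\xi_i)\,dx},
\end{equation}
which we take as the definition of $X_i$. We write $|\dot X|=\sum_i|\dot X_i|$
and
\[
(\psi,q,\pi,\varsigma)=U-\tilde U,\qquad
W=|\psi|+|q|+|\pi|+|\varsigma| .
\]
For a shock $i$ let $b_i=|(\bar u^i)'(\xi_i)|$ and $\omega_i=e^{-|\xi_i|/L}$.
Summing over the shocks, set
\[
b=\sum_i b_i1_{\cO_i},\qquad
\varrho=\sum_i\omega_i\Big(b_i+\frac1L\Big)1_{\cO_i},\qquad
\ee=\sum_i\omega_i1_{\R\setminus\cO_i}.
\]
Summing over the rarefaction waves, set $r=\sum_i u^i_x/v^i\ge0$. Finally, let
\[
\hat w=\tilde p-\tilde P+r,\qquad z=w-\hat w=q-\pi-r .
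\]
The quantities to be estimated are
\begin{gather*}
\cN=\sup_{[0,T]}\big(\|(\psi,q,\pi)\|_{H^1}
+\|\varsigma\|_{L^2\cap L^\infty}\big),\qquad
\cA=\iint\varrho W^2,\qquad \cZ=\iint z^2,\\
\cH=\iint\big(\psi_x^2+q_x^2+\pi_x^2+\pi_{xx}^2+\psi_t^2+q_t^2+\pi_t^2\big).
\end{gather*}
We assume that the shifts exist on $[0,T]$ and that
\begin{equation}\label{boot}
\cN^2+\cA+\cZ+\cH\le\delta^2 .
\end{equation}
Then $v,p,P$ lie between positive constants, $|v-\tilde v|\le CW$, and
$W\le C\delta$.

\begin{proposition}\label{prelim}
The shifts satisfy $|\dot X_i|\le C\|(\psi,\pi)\|_{L^2(|\xi_i|<1)}$ and
$\int_0^T|\dot X|^2\le C\cA$. Furthermore,
\begin{gather}
b\le C\varrho,\qquad L^{-1}|\xi_i|\,b\le CL^{-1/2}\varrho\ \text{ in }\cO_i,
\qquad \int_0^Tb\,dt\le C,\label{bb}\\
\sup_{[0,T]}\|\ee\|_{L^1\cap L^\infty}
+\int_0^T\|\ee\|_{L^1\cap L^\infty}\,dt\le Cd^{-2},\label{ee}\\
\|r\|_1+\int_0^Tr\,dt\le C,\quad \|r\|_\infty+\|r_x\|_1\le\frac{C}{d+t},\quad
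\iint r_x^2\le Cd^{-2}.\label{rr}
\end{gather}
In a rarefaction wave, $|\tilde p_x|\le Cr$ and
$|\tilde p_{xx}|+|r_t|\le C(|r_x|+r^2)$.
\end{proposition}

\begin{proof}
Suppose that the support of $\zeta(\xi_i)$ lies in $\cO_i$. Since
$\bar P^i-\sigma_i\bar u^i$ is constant, the numerator in \eqref{X} equals
$\int(\pi-\sigma_i\psi)\zeta'$. The denominator is
$\int b_i\zeta+O(\delta)\ge c_1$. This gives the bound on $\dot X_i$, and in
particular $|\dot X_i|\le|\sigma_i|/2$. So the support moves outward and stays
in $\cO_i$.

It follows that $\int_0^Tb\,dt\le C$, and that $|\xi_i|\ge d-2+|\sigma_i|t/2$
outside $\cO_i$. The left side of \eqref{ee} is therefore at most
$CL^2e^{-d/L}\le Cd^{-2}$. For large $L$ we have
$(1+|\xi_i|)b_i^{1/2}\le C\omega_i$, while $\varrho\ge2\omega_i(b_i/L)^{1/2}$
in $\cO_i$. This gives the second bound in \eqref{bb}. The first follows from
$b_i\le\omega_ib_i+L^{-1}|\xi_i|b_i$.

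For a rarefaction wave let $f=\lambda_x(\cdot,0)$. Along the characteristics,
\[
\lambda_x=\frac{f}{1+tf},\qquad \lambda_{xx}=\frac{f'}{(1+tf)^3}.
\]
Since $0\le f\le C/d$ and $f$ is unimodal,
$\|\lambda_{xx}\|_1=2\|\lambda_x\|_\infty\le C/(d+t)$. Since
$f'^2\le2\|f''\|_\infty f\le Cd^{-3}f$,
\[
\int_0^\infty\!\!\int\lambda_{xx}^2\,dx\,dt=\int_{\{f>0\}}\frac{f'^2}{4f}
\le Cd^{-2}.
\]
The remaining assertions follow, because $r=(\log\tilde v)_t$ is the product of
$\lambda_x$ and a smooth positive function of $\lambda$.
\end{proof}

Set $\cR=b(W+|\dot X|)+r(W+r)+|r_x|+\ee$. By Proposition \ref{prelim} and
\eqref{boot},
\begin{equation}\label{RR}
\iint\cR^2\le C(\cA+d^{-1}).
\end{equation}

\begin{proposition}\label{eqs}
The perturbation satisfies
\begin{align}
\psi_t+\pi_x&=O(b|\dot X|+\ee),\label{E1}\\
\psi_x-vz&=O((b+r)W+\ee),\label{E2}\\
|q_t|+|\pi_t-\pi_{xx}/v|&\le C(|z|+\cR),\label{E3}\\
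(v^2q_x)_t+\gamma Pv^2q_x&=O(|\pi_x|+|z|+\cR),\label{E4}\\
|\varsigma_t|&\le C\big(z^2+r^2+b(|q|+|\pi|+|\dot X|)+\ee\big).\label{E5}
\end{align}
The terms $\ee$ can be omitted in $\cO_\pm$.
\end{proposition}

\begin{proof}
In the region $\cO_i$ of a shock, $\tilde U$ solves \eqref{S1}--\eqref{S3} up
to the terms $\dot X_i\bar U'$. In the region of a rarefaction wave we have
$\hat w=r$, $\tilde u_t+\tilde p_x=0$, $\tilde u_x=\tilde vr$,
$\tilde p_t=-\gamma\tilde pr$ and $\tilde s_t=0$. For $|x|\le d+1$, the
functions $\hat w$ and $\tilde s_t$ and the derivatives of
$\tilde u,\tilde p,\tilde P,\hat w$ are $O(\ee)$. Hence, on the whole line,
\begin{equation}\label{back}
\begin{aligned}
&\tilde u_t+\tilde P_x=O(b|\dot X|+\ee),\qquad
\tilde u_x=\tilde v\hat w+O(\ee),\\
&\tilde p_t=-(\tilde p+g\tilde P)\hat w+O(b|\dot X|+\ee),\\
&\tilde P_t=\tilde P_{xx}/\tilde v-\gamma\tilde P\hat w
+O(b|\dot X|+|r_x|+r^2+\ee),\\
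&\tilde s_t=g\hat w^2/\tilde p+O(b|\dot X|+r^2+\ee).
\end{aligned}
\end{equation}
Subtract these relations from \eqref{S1}--\eqref{S3}, and use $w=\hat w+z$ and
$\hat w=r+O(b+\ee)$. This gives \eqref{E1}--\eqref{E3} and \eqref{E5}. In
particular,
\[
q_t=-(p+gP)z-(q+g\pi)\hat w+O(b|\dot X|+\ee),
\]
and the derivative in $x$ of the error term obeys the same bound. Differentiate
this equation in $x$, using $z_x=q_x-\pi_x-r_x$. The coefficient of $q_x$ on
the right is
\[
-(p+gP)-z-\hat w=-\gamma P-2w,
\]
and all other terms are $O(|\pi_x|+|z|+\cR)$. Since $(v^2)_t=2wv^2$, we obtain
\eqref{E4}.
\end{proof}

The flux equation controls all derivatives of the velocity and the pressure in
terms of $z$, without any derivative of $v$.

\begin{proposition}\label{high}
We have
\[
\sup_{[0,T]}\|(q_x,\pi_x,z)\|_2^2+\cH\le
C\Big(\varepsilon^2+d^{-1}+\sup_{[0,T]}\|\psi\|_2^2+\cA+\cZ\Big).
\]
\end{proposition}

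\begin{proof}
Multiply $\pi_t-\pi_{xx}/v$ by $-\pi_{xx}$ and integrate. By \eqref{E3} and
\eqref{RR}, this bounds $\sup\|\pi_x\|_2^2+\iint\pi_{xx}^2$. Then \eqref{E2}
and \eqref{E3} bound $\iint(\psi_x^2+q_t^2+\pi_t^2)$. Multiplying \eqref{E1} by
$\pi_x$ gives
\[
\frac{d}{dt}\int\psi\pi_x+\int\pi_x^2\le-\int\psi_x\pi_t+C\int|\pi_x|\cR .
\]
This bounds $\iint\pi_x^2$, and hence $\iint\psi_t^2$. Next, multiply
\eqref{E4} by $v^2q_x$. Since $P\ge c_1$, this bounds
$\sup\|q_x\|_2^2+\iint q_x^2$. Finally,
\[
\sup_{[0,T]}\|z\|_2^2\le\|z(0)\|_2^2+\iint(z^2+z_t^2),
\]
where $z_t=q_t-\pi_t-r_t$ and $\|z(0)\|_2^2\le C(\varepsilon^2+d^{-1})$.
\end{proof}

The entropy is estimated along the particle paths.

\begin{proposition}\label{entropy}
The function $\Sigma(x)=\int_0^T|\varsigma_t(x,t)|\,dt$ satisfies
\begin{align*}
\|\Sigma\|_2&\le C\big(\cA^{1/2}+\cZ+\cH+d^{-1/2}\big),\\
\|\Sigma\|_\infty&\le C\Big(\sup_{[0,T]}\big(\|(q,\pi)\|_\infty+|\dot X|\big)
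+\cZ+\cH+d^{-1/2}\Big).
\end{align*}
Moreover,
$\iint r\varsigma^2\le C\big(\varepsilon^2+d^{-1}+\delta^2(\cZ+\cH)\big)$.
\end{proposition}

\begin{proof}
We integrate \eqref{E5} in time. Since
$\|z^2\|_{L^2\cap L^\infty}\le C\|z\|_{H^1}^2$ and
$\|r^2\|_{L^2\cap L^\infty}\le C(d+t)^{-3/2}$,
\[
\int_0^T\|z^2+r^2+\ee\|_{L^2\cap L^\infty}\,dt\le C(\cZ+\cH+d^{-1/2}).
\]
For the terms containing $b$ we use $\int_0^Tb\,dt\le C$. This gives the
$L^\infty$ bound directly. With the Cauchy-Schwarz inequality it also gives
\[
\Big\|\int_0^Tb(W+|\dot X|)\,dt\Big\|_2^2\le C\iint b(W^2+|\dot X|^2)\le C\cA .
\]
In the region $\cO_i$ of a rarefaction wave $b$ vanishes, so that
$\|\Sigma\|_{L^2(\cO_i)}\le C(\cZ+\cH+d^{-1/2})$. The last assertion now
follows from $|\varsigma|\le|\varsigma(\cdot,0)|+\Sigma$, from
$\int_0^Tr\,dt\le C$ and from \eqref{boot}.
\end{proof}

We now introduce the acoustic energy and its flux. With $y=p/\tilde p$, let
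\[
\eta=\frac{\psi^2}{2}
+v\tilde p\Big(\frac yg+1-\frac\gamma g\,y^{1/\gamma}\Big),\qquad
J=\psi(q-z).
\]
Then $\eta=\frac12\psi^2+\frac{v}{2\gamma\tilde p}q^2+O(|q|^3)$, so $\eta$ is
comparable to $\psi^2+q^2$. It does not measure the entropy perturbation.

\begin{proposition}\label{acoustic}
We have
\[
\eta_t+J_x+\tfrac12vz^2\le C\big(b(W^2+|\dot X|^2)+r\varsigma^2
+\mathcal F\big),
\]
where $\mathcal F=|r_x\psi|+r^2W+\ee$ satisfies
$\iint\mathcal F\le Cd^{-1/4}$.
\end{proposition}

\begin{proof}
Write
\[
\eta-\frac{\psi^2}{2}=\frac\theta g+v\tilde p
-\frac\gamma g\,\tilde p^{\,g/\gamma}e^{s/\gamma}.
\]
By \eqref{S2} and \eqref{S4}, the time derivative of this expression is
\[
-qu_x+(1-y^{-g/\gamma})vw^2+v\tilde p_t(1-y^{1/\gamma}).
\]
By \eqref{E1} and $\pi=q-z-r$,
\[
\psi\psi_t+J_x=(q-z)\psi_x+r_x\psi+O(b|\dot X|W+\ee).
\]
By \eqref{back}, $\tilde u_x=\tilde v\hat w+O(\ee)$ and
$\tilde p_t=-\gamma\tilde p\hat w+g\hat w^2+O(r^2+b|\dot X|+\ee)$. Adding the
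two identities, and using $v=\tilde v\,e^{\varsigma/\gamma}y^{-1/\gamma}$, we
find
\begin{align*}
\eta_t+J_x={}&-z\psi_x+\tilde v\tilde p\,\hat w\,M_1+v\hat w^2M_2
+(1-y^{-g/\gamma})v(w^2-\hat w^2)\\
&+O(b|\dot X|W+\mathcal F),
\end{align*}
where
\[
M_1=\gamma e^{\varsigma/\gamma}(1-y^{-1/\gamma})-(y-1),\qquad
M_2=1-y^{-g/\gamma}+g(1-y^{1/\gamma}).
\]
Both $M_1$ and $M_2$ are $O(W^2)$. By strict concavity,
\[
M_1\le-c_1(y-1)^2+C|\varsigma||y-1|\le C\varsigma^2 .
\]
Since $\hat w=r+O(b+\ee)$ and $r\ge0$, the terms with $M_1$ and $M_2$ are at
most $C(bW^2+r\varsigma^2+\mathcal F)$. By \eqref{E2}, the sum of the first and
the fourth term is at most
\[
-vz^2+C\delta z^2+C|z|\big((b+r)W+\ee\big).
\]
Young's inequality gives the stated inequality.

By \eqref{boot},
$\int_0^T\|\psi\|_\infty^4\le C\sup\|\psi\|_2^2\iint\psi_x^2\le C$. Hence, by
\eqref{rr},
\[
\iint|r_x\psi|\le C\Big(\int_0^T\|r_x\|_1^{4/3}dt\Big)^{3/4}\le Cd^{-1/4}.
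\]
Finally, $\iint r^2W\le C\int_0^T\|r^2\|_2\,dt\le Cd^{-1/2}$.
\end{proof}

The term $bW^2$ in Proposition \ref{acoustic} has a large coefficient and no
sign. Controlling it is the purpose of the next section.

\section{A priori estimates in a shock layer}\label{seclayer}

We fix one shock, drop its index, and work in its normalized units. This
changes $L$, $\delta$ and the integrals in \eqref{layerest} below only by
constant factors. The part $\xi<0$ lies behind the shock and the part $\xi>0$
ahead of it. In the region $\cO$ of the shock we have $\tilde U=\bar U(\xi)$,
$b=\bar v'=-\bar u'$, $r=0$ and $z=q-\pi$.

Define the Rankine-Hugoniot defects
\[
\Phi=v+u-1,\qquad \Psi=u-P,\qquad \Theta=\theta-\frac g2u^2-k_0,
\]
and put $\chi=\Psi/P$ and $D=|\Phi|+|\chi|+|\Theta|$. By \eqref{profile}, the
defects vanish on every translate of the profile. In particular $D\le CW$ in
$\cO$. The following identity is the key to the paper.

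\begin{proposition}\label{identity}
Every strong solution with $P>0$ satisfies $\cE_t+F_x+Q=0$, where
\begin{align}
\cE&=\frac12\Big(\Phi^2+\frac{v\Psi^2}{P}+\frac{\Theta^2}{gP^2}\Big),\notag\\
F&=\chi(\Theta-P\Phi)-P\chi\chi_x-\tfrac12P_x\chi^2,\notag\\
Q&=P\chi_x^2-\frac{3-\gamma}{2}\,Pu_x\chi^2+\frac{P_t}{gP^3}\,\Theta^2.
\label{Q}
\end{align}
\end{proposition}

\begin{proof}
Since $u_x=\theta-vP$,
\[
Y:=\Theta-P\Phi-\Psi_x=P_x+P-Pu-\frac g2u^2-k_0 .
\]
So $Y$ and $F=\chi Y+\frac12P_x\chi^2$ belong to $L^2(0,T;H^1_{loc})$, although
$v$ and $\theta$ are merely bounded. From \eqref{S1}--\eqref{S3} we get
\[
\Phi_t=\Psi_x,\qquad \Theta_t=-gP^2\chi_x,\qquad
v\Psi_t=-Y_x-P_x\Phi-gu_x\Psi .
\]
Indeed, both sides of the last equation equal $-vP_x-P_{xx}+\gamma Pu_x$.
Therefore
\begin{align*}
\cE_t={}&\Phi\Psi_x-\chi Y_x-P_x\chi\Phi-gPu_x\chi^2
+\tfrac12(Pu_x-vP_t)\chi^2\\
&-\Theta\chi_x-\frac{P_t}{gP^3}\Theta^2 .
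\end{align*}
Write $-\chi Y_x=-(\chi Y)_x+\chi_x(\Theta-P\Phi-\Psi_x)$. The terms
$\Theta\chi_x$ cancel. So do the terms containing $\Phi$, because
$\Psi_x=P\chi_x+P_x\chi$. Moreover,
\[
-\chi_x\Psi_x=-P\chi_x^2-\tfrac12(P_x\chi^2)_x+\tfrac12P_{xx}\chi^2 .
\]
By the flux equation \eqref{S3}, the total coefficient of $\chi^2$ is
\[
\tfrac12(P_{xx}-vP_t)+\big(\tfrac12-g\big)Pu_x
=\Big(\frac\gamma2+\frac12-g\Big)Pu_x=\frac{3-\gamma}{2}Pu_x .\qedhere
\]
\end{proof}

On the profile $u_x=-b$ and $P_t=b$. So for $\gamma<3$ all three coefficients
in \eqref{Q} are positive there, at every amplitude. The next proposition shows
that the defects control the perturbation in the layer.

\begin{proposition}\label{hardy}
At each time, $\int_\cO\omega bW^2\,dx\le C\int_\cO\omega bD^2\,dx$.
\end{proposition}

\begin{proof}
Insert $v=1-u+\Phi$, $P=u-\Psi$ and $\theta=\frac g2u^2+k_0+\Theta$ into
$u_x=\theta-vP$. This gives $u_x=-B(u)+O(D)$. Since $\bar u'=-B(\bar u)$ and
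$b'=-B'(\bar u)b$, we have in $\cO$
\[
b\Big(\frac\psi b\Big)_x=f,\qquad |f|\le C(\psi^2+D).
\]
By \eqref{orth}, $\psi$ vanishes at some $\xi_0$ with $|\xi_0|\le C$. For
$\xi'$ between $\xi_0$ and $\xi$,
\[
\frac{b(\xi)}{b(\xi')}\le Ce^{-\alpha|\xi-\xi'|},\qquad
(\omega b)(\xi)\le C(\omega b)(\xi').
\]
Integrating from $\xi_0$ and using Young's inequality for convolutions, we
obtain
\[
\int_\cO\omega b\psi^2\le C\int_\cO\omega bf^2
\le C\delta^2\int_\cO\omega b\psi^2+C\int_\cO\omega bD^2 .
\]
The first term on the right is absorbed. The three formulas at the start of the
proof show that $v-\bar v$, $\pi$ and $\theta-\bar\theta$ are $O(|\psi|+D)$.
Since $p$ and $s$ are smooth functions of $(v,\theta)$, it follows that
$W\le C(|\psi|+D)$.
\end{proof}

We can now bound the acoustic energy that leaves the layer.

\begin{proposition}\label{layer}
There is a constant $K\ge1$, depending only on $\gamma$ and the shock, such
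that the weight
\[
\hat a=1-\omega\quad\text{behind the shock},\qquad
\hat a=K(1-\omega)\quad\text{ahead of it}
\]
satisfies, for $0\le t\le T$,
\begin{equation}\label{layerest}
\begin{aligned}
&\int_0^t\!\!\int_\cO\big(\hat a_xJ+\hat a_t\eta+c_1\varrho W^2\big)\\
&\qquad\le C\big(\varepsilon^2+d^{-1}+(L^{-1/2}+\delta L)\cA
+(L^{-1}+\delta)(\cZ+\cH)\big).
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Let $h(\xi)=\gamma^{-1}\exp\big(\nu(\bar v(\xi)-\bar v(-\infty))\big)$, where
$\nu>0$ is fixed in Step 1. Consider
\[
\mathcal I(t)=\int_\R\omega h\,\cE\,dx
+\frac12\int_{\xi>0}\hat a\,\varsigma^2\,dx\ge0 .
\]
By \eqref{ee}, $\mathcal I(0)\le C(\varepsilon^2+d^{-2})$. Put
$\Gamma=F-(1+\dot X)\cE$. We have $h'=\nu bh$ and $\hat a(0)=0$, so Proposition
\ref{identity} gives
\begin{equation}\label{dI}
\frac{d\mathcal I}{dt}+\int_\cO(\hat a_xJ+\hat a_t\eta)
=\int_\cO(\omega hI_1+I_2)+\int_{\xi>0}\hat a\varsigma\varsigma_t
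+\int_{\R\setminus\cO}I_3,
\end{equation}
where
\begin{gather*}
I_1=\nu b\Gamma-Q,\qquad I_3=(\omega h)'\Gamma-\omega hQ,\\
I_2=h\omega'\Gamma+\hat a'\Big(J-(1+\dot X)
\big(\eta+\tfrac12\varsigma^21_{\xi>0}\big)\Big).
\end{gather*}

\textit{Step 1. The term $I_1$.} In $\cO$ we have $u_x=-b+\psi_x$,
$P_x=-b+\pi_x$ and $P_t=(1+\dot X)b+\pi_t$. Since $\gamma<3$ and
$1+\dot X\ge\frac12$,
\begin{align*}
Q&\ge c_1(\chi_x^2+b\chi^2+b\Theta^2)-C(|\psi_x|+|\pi_t|)W^2,\\
\Gamma&\le-\tfrac18\Phi^2+C(\chi_x^2+\chi^2+\Theta^2)+C|\pi_x|W^2 .
\end{align*}
We fix $\nu$ so small that
\[
I_1\le-c_1bD^2+C(|\psi_x|+|\pi_x|+|\pi_t|)W^2 .
\]
Using Proposition \ref{hardy}, $W\le C\delta$ and $\omega\le L\varrho$, we get
\begin{equation}\label{I1}\int_\cO\omega hI_1\le-c_1\int_\cO\omega bW^2
+C\delta\int_\cO\big(L\varrho W^2+\psi_x^2+\pi_x^2+\pi_t^2\big).
\end{equation}

\textit{Step 2. The term $I_2$.} On each side of the shock we expand about the
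end state on that side. Let $v,p,c$ now denote the values at that state, and
set
\[
\psi=\beta_++\beta_-,\qquad q=c(\beta_+-\beta_-),\qquad
\beta_0=\frac{v\varsigma}{\gamma},\qquad m=\psi-\frac{q}{c^2}.
\]
To first order the perturbations of the volume and of the temperature are
$\beta_0-q/c^2$ and $p(\beta_0+gq/c^2)$. Up to errors
$O((b+\delta)W+|z|)$, therefore,
\begin{gather*}
\Phi=\beta_0+m,\qquad \Theta=p(\beta_0-gm),\\
\Psi=(1-c)\beta_++(1+c)\beta_-,\qquad cm=(c-1)\beta_++(c+1)\beta_- .
\end{gather*}
By \eqref{E2}, $\chi_x=O(|z|+|\pi_x|+bW)$. Hence, up to errors
$O\big((b+\delta)W^2+(|z|+|\pi_x|)W\big)$,
\begin{align*}
\cE&=\frac{\gamma}{c^2}\big[(c-1)^2\beta_+^2+(c+1)^2\beta_-^2\big]
+\frac{\gamma}{2g}\beta_0^2,&
\eta&=\beta_+^2+\beta_-^2,\\
F&=\frac{\gamma}{c}\big[(c-1)^2\beta_+^2-(c+1)^2\beta_-^2\big],&
J&=c(\beta_+^2-\beta_-^2).
\end{align*}
The terms of $I_2$ that contain $\dot X$ contribute errors of the same size.

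Behind the shock $\omega'=-\hat a'=\omega/L$ and $h=\gamma^{-1}+O(b)$. The
quadratic part of $LI_2/\omega$ is that of $\gamma^{-1}(F-\cE)-(J-\eta)$, namely
\[
-\frac{(c-1)(2c-1)}{c^2}\,\beta_+^2-\frac{(c+1)(2c+1)}{c^2}\,\beta_-^2
-\frac{1}{2g}\,\beta_0^2 .
\]
It is negative definite, since $c>1$ by \eqref{lax}.

Ahead of the shock $\omega'=-\omega/L$ and $\hat a'=K\omega/L$. The quadratic
part of $LI_2/\omega$ is a form independent of $K$ plus
\[
-K\Big[(1-c)\beta_+^2+(1+c)\beta_-^2+\tfrac12\varsigma^2\Big].
\]
Since $c<1$ on this side, we can fix $K$ so large that the sum is negative
definite.

We have $W^2\le C(\psi^2+q^2+\varsigma^2+z^2)$. So for small $\delta$ we
conclude that, throughout $\cO$,
\begin{equation}\label{I2}
I_2\le-c_1\frac\omega LW^2+\frac CL\big(\varrho W^2+z^2+\pi_x^2\big).
\end{equation}

\textit{Step 3. The remaining terms.} By \eqref{E5}, Proposition \ref{prelim}
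and $\hat a\le C|\xi|/L$,
\[
\int_0^t\!\!\int_{\xi>0}\hat a\varsigma\varsigma_t
\le C\delta\cZ+CL^{-1/2}\cA .
\]
Outside $\cO$ the defects and $u_x$ are bounded, so that
$I_3\le C\ee(1+|\pi_x|+|\pi_t|)$. By \eqref{ee} and \eqref{boot}, the integral
of this bound over space and time is at most $Cd^{-1}$.

The negative terms in \eqref{I1} and \eqref{I2} together control
$\int_\cO\varrho W^2$. Integrating \eqref{dI} in time and discarding
$\mathcal I(t)\ge0$ proves \eqref{layerest}.
\end{proof}

\section{Global existence and large time behavior}\label{secglo}

\begin{proposition}\label{close}
One can fix $L$, $\delta$ and $C_*$, depending only on $\gamma$, the Riemann
solution and $S$, so that \eqref{boot} and $d\ge L^2$ imply
\[
\cN^2+\cA+\cZ+\cH\le C_*(\varepsilon^2+d^{-1/4}).
\]
\end{proposition}

\begin{proof}
Let $\hat a_i$ be the weights of Proposition \ref{layer}. For $0<\tau<1$ set
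\[
a=\tau+\prod_i\hat a_i,
\]
where an empty product equals $1$. Then $\tau\le a\le C$, and
$a\le\tau+C|\xi_i|/L$. The region $\cO_i$ lies behind the other shock, if there
is one, and the weight of that shock is $1+O(\ee)$ there. Consequently
\[
a_xJ+a_t\eta=\sum_i1_{\cO_i}\big(\hat a_{i,x}J+\hat a_{i,t}\eta\big)+O(\ee).
\]
By Proposition \ref{prelim},
\[
\iint ab\,(W^2+|\dot X|^2)\le C(\tau+L^{-1/2})\cA .
\]
Multiply the inequality of Proposition \ref{acoustic} by $a$ and integrate.
Using Proposition \ref{layer} for each shock, and Proposition \ref{entropy} for
$\iint r\varsigma^2$, we get
\begin{align*}
\tau\Big(\sup_{[0,T]}\|(\psi,q)\|_2^2+\cZ\Big)+\cA
\le{}&C(\varepsilon^2+d^{-1/4})+C(\tau+L^{-1/2}+\delta L)\cA\\
&+C(L^{-1}+\delta)(\cZ+\cH).
\end{align*}
Insert the bound for $\cH$ from Proposition \ref{high}. Then choose $\tau$
small, $L$ large depending on $\tau$, and $\delta$ small depending on $\tau$
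and $L$. All terms on the right except the data terms are absorbed. Together
with Proposition \ref{high}, this gives
\[
\sup_{[0,T]}\|(\psi,q,q_x,\pi_x,z)\|_2^2+\cA+\cZ+\cH
\le C_*(\varepsilon^2+d^{-1/4}).
\]
The remaining parts of $\cN$ are estimated in turn, after enlarging $C_*$.
First, $\|\pi\|_2\le\|q\|_2+\|z\|_2+Cd^{-1/2}$. Then Propositions \ref{prelim}
and \ref{entropy} bound $\|\varsigma\|_{L^2\cap L^\infty}$. Finally,
\eqref{E2} bounds $\|\psi_x\|_2$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Let $L,\delta,C_*$ be as in Proposition \ref{close}. Choose $d_0\ge L^2$ and
$\varepsilon_0$ so that $C_*(\varepsilon_0^2+d_0^{-1/4})\le\delta^2/2$, and so
that $\cN\le\delta/2$ at $T=0$. Proposition \ref{local} gives a local solution,
and \eqref{X} gives the shifts. The left side of \eqref{boot} is continuous in
$T$, and by Proposition \ref{close} it cannot reach $\delta^2$.

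On bounded time intervals the shifts, the norms that control the existence time
in Proposition \ref{local}, and the reciprocal of the denominator in \eqref{X}
thus stay bounded. So the solution and the shifts are global, and Proposition
\ref{close} holds with $T=\infty$. This proves (i).

Let $f$ be any of $\psi,q,\pi$. Then $f$ is bounded in $H^1$, and
$f_x,f_t\in L^2(\R\times(0,\infty))$. Hence
$\|f\|_\infty^4\le4\|f\|_2^2\|f_x\|_2^2$ is integrable in time, and
\[
\|f(t)-f(t')\|_\infty^2\le C\|f(t)-f(t')\|_2\le C|t-t'|^{1/2}.
\]
It follows that $\|f(t)\|_\infty\to0$. By Proposition \ref{prelim},
$\dot X_i\to0$ as well. This proves (ii).

By Proposition \ref{entropy}, $\int_0^\infty|\varsigma_t|\,dt\in L^2$, so
$\varsigma$ converges in $L^2$. By \eqref{E5},
\begin{align*}
\Big\|\int_t^\infty|\varsigma_t|\,dt'\Big\|_\infty
\le{}&C\int_t^\infty\big(\|z\|_{H^1}^2+\|r\|_\infty^2+\|\ee\|_\infty\big)dt'\\
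&+C\sup_{t'\ge t}\big(\|(q,\pi)\|_\infty+|\dot X|\big).
\end{align*}
The right side tends to zero as $t\to\infty$, which proves (iii).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{single}}]
We may assume that the shock moves to the right. Apply Theorem \ref{main} to
the Riemann solution that consists of this shock alone, with a trivial left
wave and constant $s^\sharp$, after translating the data by $2d$. The pattern
$\tilde U$ differs from the shifted profile by at most $Ce^{-c_1(d+t)}$ in
$H^1$. This gives global existence and the two convergence statements. It also
gives the uniform bound, with $C(\varepsilon+d^{-1/8})$ in place of
$C\varepsilon$. The solution and the shift defined by \eqref{orth} do not
depend on $d$, so we may let $d\to\infty$.
\end{proof}

\end{document}
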